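# Existence and inelastic collisions of finite-amplitude multi-solitons in the Serre–Green–Naghdi model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Serre–Green–Naghdi (SGN) equations are proved to have exact solutions that converge exponentially, in the remote past, to any prescribed sum of solitons with distinct speeds. For every number $N\ge2$ of solitons and almost every choice of speeds, no such solution undergoes an elastic collision. Amplitudes and directions are arbitrary, and the solitons need not be stable. Co-moving solitons are shown, for almost all speeds, to leave a wake that never disappears. The obstruction is an exponential wave produced when the tail of one soliton is reflected by its neighbour.

## 1. Introduction

The SGN equations (Serre 1953; Su & Gardner 1969; Green & Naghdi 1976) describe long surface waves of finite amplitude. They have solitary waves of every height and reduce to the Korteweg–de Vries (KdV) equation for weak unidirectional waves. KdV solitons collide elastically, and it is natural to ask how much of this behaviour survives in the SGN model.

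Small residuals after SGN collisions have been computed since Mirie & Su (1982). Fu, Kurganov, Na & Zeitlin (2024) simulated double, triple and frontal collisions at high resolution. They found that the solitons recover up to a wake, which is very weak in the co-moving case, and conjectured that multi-soliton configurations are attracting quasi-exact solutions. This evidence is numerical. Li (2001) proved spectral stability of a single small soliton. We know of no proof that SGN multi-solitons exist, or that the wake is non-zero.

For other equations more is known. Ming, Rousset & Tzvetkov (2015) constructed multi-solitons of small capillary–gravity waves from high-order approximate solutions. Combet (2011) classified multi-solitons of supercritical KdV equations by their unstable modes. Martel, Merle & Mizumachi (2010) proved inelasticity for the BBM equation when one soliton is small. For the quartic KdV equation, Martel & Merle (2015) proved inelasticity in a range of close speeds by comparing the spatial tails imposed by the past and by the future. Liu & Yang (2026) extended this to all pairs of speeds, using among other tools a pairing of mirror-image solutions of the linearized equation. We borrow the approximation and classification schemes, the comparison of tails and the mirror pairing from these works.

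In this paper we construct SGN multi-solitons of arbitrary amplitude and prove that their collisions are inelastic for almost all speeds. Two ingredients are new. One is an explicit long-wave reflection coefficient that is non-zero at every amplitude. The other is a non-resonance argument showing that neither further solitons nor unknown unstable modes can cancel the reflected wave.

## 2. SGN equations, their solitons, and key points of the linear theory

### 2.1. Equations in the mass coordinate

The bottom is flat. We measure depth in units of $h_\infty$, distance in units of $h_\infty/\sqrt3$ and velocity in units of $\sqrt{gh_\infty}$. With $\mathcal D=\partial_t+u\partial_x$, the equations are
$$\mathcal Dh+hu_x=0,\qquad h\,\mathcal Du+P_x=0,\qquad P=\tfrac12(h^2-1)+h^2\mathcal D^2h .$$
Put $dm=h\,dx-hu\,dt$ and $v=1-1/h$. From now on $\partial_t$ is taken at fixed $m$. Then $v_t+u_m=0$ and $u_t+P_m=0$, so
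$$v_{tt}=P_{mm},\qquad P=h^4v_{tt}+G,\qquad G=\tfrac12(h^2-1)+2h^5v_t^2. \tag{2.1}$$
The energy density $\mathcal E=\frac12u^2+\frac12h_t^2+(h-1)^2/(2h)$ satisfies $\mathcal E_t+(Pu)_m=0$. We can rewrite (2.1) as
$$(h^{-4}-\partial_m^2)P=h^{-4}G,\qquad v_{tt}=h^{-4}(P-G). \tag{2.2}$$
This is a smooth ordinary differential equation $z_t=\Phi(z)$ for $z=(v,v_t)$ on the open set $\{v<1\}$ of $X=C_0(\mathbb R)^2$, cf. Inci (2023). Solutions are understood in this sense.

We shall need a weighted bound. Let $a<b<1$, let $h$, $1/h$ and $v_t$ be bounded, and let $h^{-4}\ge b^2$ outside a bounded number of intervals of bounded length. The logarithmic decay rate $k>0$ of a decaying solution of $\psi''=h^{-4}\psi$ obeys $k'=k^2-h^{-4}$. Hence $k\ge b\tanh b(m_1-m)$ on any interval ending at $m_1$ on which $h^{-4}\ge b^2$. The Green function in (2.2) is therefore $O(e^{-b|m-m'|})$, and for such states
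$$\|\varpi(\Phi(z)-\Phi(\tilde z))\|_\infty\le C_a\|\varpi(z-\tilde z)\|_\infty\quad\text{whenever } |(\log\varpi)'|\le a. \tag{2.3}$$

For $|c|>1$ put $\sigma=\sqrt{c^2-1}$ and $\kappa=\sigma/|c|$. The soliton of speed $c$ and height $c^2$ is the even function $h=H(s)$, $v=V(s)$ of $s=y/c$, where $y=m-ct$. It is given by
$$H''=\frac{1+2c^2V}{2H^2}-\frac12,\qquad H=c^2-Z^2,\quad Z'=\tfrac12V,\quad |Z|<\sigma. \tag{2.4}$$
For large $|y|$, $V$ is a convergent power series in $e^{-\kappa|y|}$ with a non-zero first-order coefficient.

### 2.2. Exponential waves and eigenvalues

A *mode* is a pair $(\mu,\omega)\in\mathbb C^2$ such that $e^{\mu m+\omega t}$ solves (2.1) linearized at rest, that is, $\omega^2(1-\mu^2)=\mu^2$. In the strip $|\mathrm{Re}\,\mu|<1$ this means $\omega=\pm f(\mu)$, where
$$f(\mu)=\mu/\sqrt{1-\mu^2},\qquad f(\kappa)=|c|\kappa .$$
The *rate* of any exponent $(\mu,\omega)$ along the ray $m=ct$ is $\omega+c\mu$. For $r>0$, let $\nu_\pm(c,r)\in(0,1)$ solve $f(\nu)\pm c\nu=r$. By convexity of $f$, these numbers are unique and increase with $r$.

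**Lemma 1.** *In the strip, $\mathrm{Re}f(\mu)$ has the sign of $\mathrm{Re}\,\mu$, and $|\mathrm{Re}f(\mu)|\le f(|\mathrm{Re}\,\mu|)$. If $\mathrm{Re}\,\lambda=r>0$, each of the four modes of rate $\lambda$ satisfies*
$$\mathrm{Re}\,\mu\ge\nu_+(c,r)\quad\text{or}\quad \mathrm{Re}\,\mu\le-\nu_-(c,r),$$
*with equality only for real $\lambda$ and $\mu$. For $c>1$, exactly one of them has $\mathrm{Re}\,\mu<0$.*

*Proof.* Write $\mu=\tanh(p+iq)$ with $|q|<\pi/2$, and put $S=\sinh p$, $C=\cos q$. Then $\mathrm{Re}f=SC$ and $\mathrm{Re}\,\mu=S\sqrt{1+S^2}/(S^2+C^2)$. The inequality follows from
$$\sqrt{(1+S^2)(1+S^2C^2)}\ge1+S^2C\ge C(S^2+C^2),$$
where the last step is strict if $q\ne0$. Thus $r\le f(|\mathrm{Re}\,\mu|)+c\,\mathrm{Re}\,\mu$ for roots in the strip, which gives the alternative. No root crosses the imaginary axis. As $\lambda\to+\infty$ the roots behave like $1,-1,\lambda/c,\lambda/c$, which gives the count. ∎

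In the norm with weight $e^{\varepsilon m}$, $|\varepsilon|<1$, the bounded convolution operator $\Phi'(0)$ consequently has its spectrum in $|\mathrm{Re}\,\lambda|\le f(|\varepsilon|)$. Hence
$$\|e^{t\Phi'(0)}\|\le C_\delta\, e^{(f(|\varepsilon|)+\delta)|t|}\quad\text{for every }\delta>0. \tag{2.5}$$

In the frame of a soliton $z_c$, the linearized flow has generator $L=c\partial_y+\Phi'(z_c)$. By an *eigenvalue* we always mean one with positive real part. An *eigenmode* is a spatially decaying solution $e^{\lambda t}p(t,y)$ of the linearized equation, with $\mathrm{Re}\,\lambda>0$ and $p$ polynomial in $t$.

**Lemma 2.** *For each $\rho>0$, the spectrum of $L$ in $\mathrm{Re}\,\lambda\ge\rho$ consists of finitely many eigenvalues of finite multiplicity. On the complementary invariant subspace, $\|e^{tL}\|\le Ce^{\rho t}$ for $t\geq0$.*

*Proof.* By (2.2), $\Phi'(z_c)=M(y)+K$. The matrix $M$ tends exponentially to the generator $M_0$ of the oscillator $v_{tt}=-v$. The operator $K$ differs by a compact operator from a convolution $K_0$ with integrable kernel.

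The groups $S(t)$ and $S_0(t)$ generated by $c\partial_y+M$ and $c\partial_y+M_0$ are bounded, because $M-M_0$ is integrable along characteristics. Their difference is a translation times a matrix vanishing at infinity, so its products with $K_0$ are compact. Comparing the Dyson series in $K$ and $K_0$ term by term shows that
$$e^{tL}-e^{t(c\partial_y+\Phi'(0))}-S(t)+S_0(t)$$
is compact. By (2.5), the essential growth bound of $e^{tL}$ is at most zero. The statement is the standard consequence of this (Engel & Nagel 2000, Theorem V.3.1). ∎

### 2.3. Reflection and transmission by a soliton

Perturbations $e^{\lambda t}p(y)$ of a soliton obey a fourth-order ordinary differential equation, whose solutions have exponential expansions at $\pm\infty$. Suppose that $\lambda>0$ is not an eigenvalue and that $\nu_++\nu_-\notin\kappa\mathbb N$. We define two coefficients.

- Take the solution that is asymptotic to $e^{-\nu_-y}$ at $-\infty$ and decays at $+\infty$. Let $\mathcal R$ be its coefficient of $e^{\nu_+y}$ at $-\infty$.
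- For $c>1$, take the solution that is asymptotic to $e^{\nu_+y}$ at $+\infty$ and decays at $-\infty$. Let $\mathcal T$ be its coefficient of $e^{\nu_+y}$ at $-\infty$.

Both solutions are unique by Lemma 1, and they are constructed below. Call $(c,\lambda)$ *regular* if the two suppositions hold, $\mathcal R\ne0$ and, when $c>1$, $\mathcal T\neq0$.

**Lemma 3.** *The regular set is open. For each $c$ it contains all but countably many $\lambda>0$. It also contains all small $\lambda>0$, locally uniformly in $c$.*

*Proof. Step 1: meromorphic dependence on $\lambda$.* Let $c>1$ and $\delta h=e^{\lambda t}\eta(s)$. The linearization of (2.1) is equivalent to the following system for $Y=(\eta,w,\xi,\zeta)$:
$$\eta'=\lambda\eta+w,\quad w'=\lambda w-q\eta-\frac{c^2(2\xi-\zeta)}{H^2},\quad \xi'=\frac{\lambda\eta}{H^2},\quad \zeta'=\lambda\xi. \tag{2.6}$$
Here $c^2\delta v-\delta P=e^{\lambda t}c^2(2\xi-\zeta)$, and
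$$q=\frac{1+2c^2}{H^3}-\frac{3c^2}{H^4}=-\sigma^2+(6c^2-3)(H-1)+\cdots .$$
The limiting system has solutions $e^{\alpha s}Y_\alpha$, where $Y_\alpha=(1,\alpha-\lambda,\lambda/\alpha,\lambda^2/\alpha^2)$ and
$$\Delta(\alpha):=(\alpha-\lambda)^2+1-c^2(1-\lambda/\alpha)^2=0 .$$
The roots $\alpha_\pm=\pm c\nu_\pm$ are simple, and the other two have real part greater than $\alpha_+$. Let $F_\pm=e^{\alpha_\pm s}(Y_{\alpha_\pm}+\cdots)$ be the Frobenius solutions at $+\infty$, in powers of $e^{-\sigma s}$. Then $F_-$ is analytic in $\lambda>0$. The solution $F_+$ is meromorphic, with poles only on the discrete set where $\alpha_+-\alpha_-\in\sigma\mathbb N$.

Take two solutions, and let tildes denote the components of the second one at $-s$. Differentiation using (2.6) shows that the symmetric form
$$B=\lambda(w\tilde\eta+\eta\tilde w)-c^2(2\xi\tilde\xi-\zeta\tilde\xi-\xi\tilde\zeta)$$
is independent of $s$. Taking its constant term at $-\infty$, we find that the coefficient of $e^{\alpha_\pm s}$ in a solution $F$ at $-\infty$ is $B(F,F_\pm)/n_\pm$, where $n_\pm=\lambda\Delta'(\alpha_\pm)\ne0$.

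Write $B_{ij}=B(F_i,F_j)$. The positive eigenvalues are the zeros of $B_{--}$. The solution defining $\mathcal R$ is a multiple of $F_-$. The one defining $\mathcal T$ is $F_+-(B_{+-}/B_{--})F_-$, and its mirror image defines $\mathcal R$ for the speed $-c$. Thus
$$\mathcal R(c,\lambda)=\frac{n_-B_{+-}}{n_+B_{--}},\qquad \mathcal R(-c,\lambda)=-\frac{B_{+-}}{B_{--}},\qquad \mathcal T=\frac{B_{++}B_{--}-B_{+-}^2}{n_+B_{--}} .$$
Openness follows by continuity. By meromorphy, it remains only to prove regularity for $c>1$ and small $\lambda$.

*Step 2: a basis at $-\infty$.* As $\lambda\to0$, we have $\alpha_-=-\sigma-\lambda/\sigma^2+O(\lambda^2)$. Two roots tend to zero, with $\lambda/\alpha_+\to1+1/c$ and $\lambda/\alpha_*\to1-1/c$. The fourth tends to $\sigma$.

Let $H-1\sim h_*e^{\sigma s}$ at $-\infty$. No root has real part near $\sigma/2$, so variation of constants on a half-line gives a basis of solutions, analytic in $(c,\lambda)$ up to and including $\lambda=0$. Up to $O(e^{\sigma s/2})$, it has the form
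$$G_0=e^{\alpha_-s}(Y_{\alpha_-}+h_*e^{\sigma s}\hat Y),\quad G_1=e^{\alpha_+s}Y_{\alpha_+},\quad G_2=e^{\alpha_*s}Y_{\alpha_*},\quad G_3=0 .$$
We must check that $\hat Y$ is regular at $\lambda=0$. Put $\hat v=\hat\eta-2$ and $\hat r=\lambda/(\alpha_-+\sigma)$, so that $\hat r\to-\sigma^2$. The last two equations of (2.6) give $\hat\xi=\hat r\hat v$ and $\hat\zeta=\hat r^2\hat v$. The first two give a scalar linear equation, which at $\lambda=0$ reads
$$-\sigma^2(\hat v+2)+6c^2-3=c^2(2\sigma^2+\sigma^4)\hat v .$$
It is uniquely solvable, with $\hat v=(4c^2-1)/(c^6-1)$.

Let $\ell=\zeta-(1-1/c)\xi$. At $\lambda=0$, the limits of $\ell$ at $-\infty$ on $G_0,G_1,G_2,G_3$ are respectively
$$\frac{h_*\sigma^2(4c^2-1)}{c(c^3+1)},\qquad \frac{2(c+1)}{c^2},\qquad0,\qquad0. \tag{2.7}$$

*Step 3: reflection.* The solution $F_-$ is also analytic at $\lambda=0$. Denote its Taylor coefficients by subscripts. By (2.4) and (2.6), after a normalization,
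$$\eta_0=H',\quad \xi_0=\zeta_0=\zeta_1=0,\quad \xi_1=V,\quad \eta_1=sH'-c\,\partial_cH .$$
All of these decay at $-\infty$. Hence the coefficient of $G_i$ in $F_-$ is $k_i\lambda^2+O(\lambda^3)$ for $i=0,1,2$.

At second order, $\zeta_2'=V$ and $\xi_2'=sV'-c\,\partial_cV$. Since $\int V\,ds=4\sigma$,
$$\zeta_2(-\infty)=-4\sigma,\qquad \xi_2(-\infty)=4(2c^2-1)/\sigma. \tag{2.8}$$
Also,
$$\eta_2''+q\eta_2=2\eta_1'-H'-c^2(2\xi_2-\zeta_2)/H^2 .$$
Multiplying by $H'$ and integrating by parts gives
$$2\sigma^2h_*k_0=\int(2H'\eta_1'-H'^2)\,ds+c^2\int V(2\xi_2'-V)\,ds=-c\,\frac{dI}{dc}.$$
Here, with $c=\cosh\theta$,
$$I=\int(H'^2+c^2V^2)\,ds=2\int_{-\sigma}^{\sigma}(c^2+Z^2)V\,dZ=8\sigma+\tfrac{16}3\sigma^3-8c\theta .$$
Since $dI/dc=8(2c\sigma-\theta)>0$, we have $k_0\ne0$. So small $\lambda>0$ is not an eigenvalue.

Now apply $\ell$ at $-\infty$ and use (2.7) and (2.8):
$$\frac{c+1}{2c^2}\,k_1=\frac{(4c^2-1)(2c\sigma-\theta)}{c^3+1}-\frac{\sigma(3c^2+c-1)}{c(c+1)}. \tag{2.9}$$
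Because $\theta<\sinh\theta=\sigma$, the right-hand side exceeds
$$\frac{\sigma(c-1)(5c^3+3c^2-1)}{c(c^3+1)}>0 .$$
Thus $\mathcal R\to k_1/k_0\ne0$ at every amplitude.

*Step 4: transmission.* Take a solution $F=e^{\alpha_+s}Y_{\alpha_+}+O(e^{-\sigma s/2})$ at $+\infty$, analytic at $\lambda=0$. At $\lambda=0$ its components $\xi$ and $\zeta$ are constant, and $\eta''+q\eta$ is a multiple of $H^{-2}$. As $\int H'H^{-2}ds=0$, pairing with $H'$ shows that the $G_0$ coefficient of $F$ is $O(\lambda)$. Applying $\ell$ shows that its $G_1$ coefficient is $1+O(\lambda)$.

To remove $G_0$ we subtract $O(\lambda^{-1})F_-$. This changes the $G_1$ coefficient by $O(\lambda)$, so $\mathcal T\to1$. ∎

## 3. Results

Let $c_1>\dots>c_N$ with $|c_j|>1$, and put $y_j=m-c_jt$. Let $V_j(y_j)$ be arbitrary translates of the corresponding solitons, with states $z_j$. A solution is an *incoming $N$-soliton* if
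$$\Big\|z-\sum_j z_j\Big\|_X=O(e^{\rho t})\quad\text{as }t\to-\infty,\text{ for some }\rho>0 .$$
Its collision is *elastic* if the solution is global and also converges exponentially, as $t\to+\infty$, to a sum of solitons with the same speeds and arbitrary shifts.

**Theorem.** *For every $N\ge2$ there is a Lebesgue-null set $\mathcal Z_N$ of speed vectors such that the following hold.*

*(a) An incoming $N$-soliton exists for all distinct speeds and all shifts.*

*(b) If the speeds are outside $\mathcal Z_N$, no incoming $N$-soliton has an elastic collision.*

*(c) Let the speeds be outside $\mathcal Z_N$ and all positive. Suppose an incoming $N$-soliton is global, with $h$, $1/h$ and $h_t$ bounded. Then, for every $\gamma>1$,*
$$\limsup_{t\to+\infty}\ \sup_{m<\gamma t}\big(|h-1|+|h_t|\big)>0\qquad\text{or}\qquad\liminf_{t\to+\infty}\int_{m<\gamma t}\mathcal E\,dm>0 .$$
*In particular, $(h-1,u)$ does not approach in $H^1\times H^2$, at any rate, a finite sum of right-moving solitons of any number and speeds.*

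*(d) For $N=2$ and the solution constructed in (a), conclusions (b) and (c) hold for every pair $c_1>c_2$ in a neighbourhood of the diagonal $\{c_1=c_2>1\}$.*

### 3.1. Incoming multi-soliton configurations

For $t<0$, the rays $m=c_jt$ separate sectors $S_0,\dots,S_N$, numbered from left to right. Fix $\rho>0$, and let $\Lambda_1,\dots,\Lambda_N$ be the smallest sets obeying these rules.

1. $\Lambda_j$ contains the eigenvalues of soliton $j$ with real part at least $\rho$.
2. Ray $j$ *sends* into the sector on its left its tail $(\kappa_j,-c_j\kappa_j)$ and all modes with $\mathrm{Re}\,\mu>0$ and rate in $\Lambda_j$. It sends to the right its tail $(-\kappa_j,c_j\kappa_j)$ and all modes with $\mathrm{Re}\,\mu<0$ and rate in $\Lambda_j$.
3. $\Lambda_j$ is closed under addition and contains the rate, along ray $j$, of every mode sent towards it by a neighbour.

Passing from ray $j$ to a neighbour $i$ raises the real part of a rate by $|c_i-c_j|\,|\mathrm{Re}\,\mu|$. All elements of $\Lambda_j$ therefore have real part above a positive constant. By Lemma 1 the increments are also bounded below, so only finitely many rates have real part below a given number.

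An exponent is *admissible* in a sector if it is a sum of modes sent into that sector. Its rate along a bordering ray $j$ lies in $\Lambda_j$, except that multiples of the tail of soliton $j$ have rate zero.

A *formal solution* is a family of real series
$$\mathcal U_j=V_j(y_j)+\sum_{\lambda\in\Lambda_j}e^{\lambda t}p_{j\lambda}(t,y_j)$$
with three properties.

- Each $\mathcal U_j$ solves (2.1) order by order, and $p_{j\lambda}$ is polynomial in $t$ and smooth in $y_j$.
- As $y_j\to\pm\infty$, each term has a differentiable asymptotic expansion in functions $Q(m,t)e^{\mu m+\omega t}$, with $Q$ polynomial and $(\mu,\omega)$ admissible.
- In each inner sector, the two bordering rays give the same expansion.

Formal solutions are built by induction on $\mathrm{Re}\,\lambda$. The term $e^{\lambda t}p_{j\lambda}$ must solve the equation linearized at $V_j$, forced by products of earlier terms whose rates add up to $\lambda$.

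An exponent that grows away from ray $j$ has a rate of smaller real part at the neighbouring ray, so its coefficient is already prescribed there. An exponent with $\mathrm{Re}\,\mu=0$ is not a mode, so the equation determines its coefficient uniquely. These prescriptions are consistent. Indeed, the equation for a coefficient is the same from either side, and it involves only proper summands of the exponent, whose coefficients agree by induction or by prescription.

After subtracting these finitely many terms with cut-offs, the forcing decays exponentially. By Lemma 2, $\lambda$ is at worst a pole of the resolvent of $L$, so there is a decaying solution polynomial in $t$. Variation of constants gives its expansions, in which the only new exponents are modes sent by ray $j$ plus multiples of its tails. This completes the step. The term is unique up to an eigenmode.

**Proposition 1.** *Every formal solution yields an incoming $N$-soliton. Conversely, given an incoming $N$-soliton and $a\in(0,1)$, there are a formal solution and $a'>a$ such that, throughout the interval of existence,*
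$$v=\sum_{\mathrm{Re}\,\mu\le a}Q_{\mu\omega}(m,t)e^{\mu m+\omega t}+O(e^{a'm})\qquad(m\to-\infty). \tag{3.1}$$
*The sum is the finite part of the expansion in $S_0$ with $\mathrm{Re}\,\mu\le a$. The analogous statement holds at $+\infty$ with $S_N$.*

*Proof. Step 1: existence.* Let $g(r)=\nu_+(\max|c_j|,r)$. This function is concave, vanishes at $0$ and tends to $1$. By Lemma 1 and subadditivity, an admissible exponent of rate $\lambda$ in an outer sector has
$$|\mathrm{Re}\,\mu|\ge g(\mathrm{Re}\,\lambda). \tag{3.2}$$
So we can choose $a'\in(a,1)$ such that no such exponent has $a<|\mathrm{Re}\,\mu|\le a'$.

Take $R$ large, with $g(R)>a'$, and truncate each $\mathcal U_j$ at $\mathrm{Re}\,\lambda\le R$. Put
$$A=\sum_j\phi_j(m/t)\,\mathcal U_j^R,\qquad z_A=(A,A_t).$$
Here $\phi_j$ is a smooth partition of unity whose transitions lie in the middle thirds of the inner sectors.

Admissible exponents have rates of non-negative real part at both borders. Hence $e^{\lambda t}p_{j\lambda}=O(e^{t\,\mathrm{Re}\lambda/4})$ on the support of $\phi_j$, with all derivatives. Likewise, neighbouring truncations differ by $O(e^{Rt/4})$ on their overlap. The residual of $\mathcal U_j^R$ consists of products whose total rate has real part above $R$. Using (3.2) in the outer sectors and the Green function bound, we obtain for large $R$
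$$\|e^{a'|m|}(\partial_tz_A-\Phi(z_A))\|_\infty=O(e^{Rt/5}).$$

The constant in (2.3) is independent of $R$ for sufficiently negative $t$. Integration from $-\infty$ is therefore a contraction for large $R$, and gives a solution with
$$\|e^{a'|m|}(z-z_A)\|_\infty=O(e^{Rt/5}). \tag{3.3}$$
By Gronwall's inequality, this is the only solution with $\|z-z_A\|_X=O(e^{Rt/7})$. For the same reason it does not depend on the large number $R$.

*Step 2: every incoming $N$-soliton has this form.* Let $z$ be given. Start from a formal solution built without rule 1, and choose $\rho$ so that $r=z-z_A=O(e^{\rho t})$ in $X$. Let $\beta_*\ge\rho$ be the supremum of the decay exponents of $r$. Suppose $\beta_*<R/6$, and take $\beta$ slightly below $\beta_*$. Below, $\delta>0$ denotes small constants independent of this choice.

Put $W_j=\Phi'(z_j)-\Phi'(0)$. For small $\varepsilon$, the resolvent identity and the Green function bound show that $e^{\varepsilon|y_j|}W_je^{\varepsilon|y_j|}$ is bounded. They also give
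$$r_t=\Big(\Phi'(0)+\sum_jW_j\Big)r+O(e^{(\beta+\delta)t}).$$
Define $r_j=\int_{-\infty}^te^{(t-t')\Phi'(0)}W_jr\,dt'$. By (2.5), for small $\varepsilon$,
$$r-\sum_jr_j=O(e^{(\beta+\delta)t}),\qquad |r_j|\le Ce^{\beta t-\varepsilon|y_j|}.$$
The rays separate linearly, so $W_jr_i=O(e^{(\beta+\delta)t})$ for $i\neq j$. Thus
$$\partial_tr_j=\Phi'(z_j)r_j+O(e^{(\beta+\delta)t}).$$
By Lemma 2, $r$ is a sum of eigenmodes with $\mathrm{Re}\,\lambda=\beta_*$, plus a remainder with a strictly larger decay exponent.

Add these eigenmodes to the formal solution and rebuild its higher terms. The only exponents affected in an inner sector have rates of real part at least $\beta_*$ at both borders. So on the support of $\phi_j$, the change in a term with $\mathrm{Re}\,\lambda>\beta_*$ has decay exponent at least $\beta_*+(\mathrm{Re}\,\lambda-\beta_*)/4$. Cutting off the eigenmodes also produces only faster-decaying errors.

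Thus $\beta_*$ strictly increases. There are finitely many eigenvalues with real part at least $\rho$, so after finitely many steps $\beta_*\ge R/6$. By uniqueness, (3.3) holds.

*Step 3: later times.* Estimate (3.3) gives (3.1), together with its time derivative, for very negative $t$. The finite sum in (3.1) is defined for all $t$ and solves (2.1) up to $O(e^{a'm})$, locally uniformly in $t$. On a compact time interval, cut it off far to the left and apply (2.3) with bounded truncations of the weight $1+e^{-a'm}$. Gronwall's inequality then propagates (3.1). The argument at $+\infty$ is the same. ∎

Taking a formal solution built without rule 1 proves part (a).

### 3.2. Soliton collisions

#### 3.2.1. The exceptional speeds

After reflecting $m\to-m$ if necessary, we may assume that $c_1>1$ and that either $N=2$ or $c_2>1$. Define
$$\lambda_2=\kappa_1(c_1-c_2),\qquad \nu=\nu_+(c_2,\lambda_2),\qquad \lambda_1=f(\nu)+c_1\nu=(\kappa_1+\nu)(c_1-c_2).$$
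The tail of soliton 1 reaches soliton 2 with rate $\lambda_2$. It is reflected into the mode $(\nu,f(\nu))$, which returns to soliton 1 with rate $\lambda_1$. Note that $\nu_-(c_2,\lambda_2)=\kappa_1$ and $\nu_+(c_1,\lambda_1)=\nu$. If $c_2>1$, then $\nu<\kappa_1$.

Let $\mathbb K\subset\mathbb C$ be the algebraic closure of the field generated by $c_2,\dots,c_N$ and the eigenvalues of these solitons. It is countable by Lemma 2. Let $\Sigma(c_1)$ be the set of finite sums of eigenvalues of soliton 1, including $0$. We define $\mathcal Z_N$ by the failure of at least one of the conditions

- (G1) $c_1\notin\mathbb K$;
- (G2) $(c_1,\lambda_1)$ and $(c_2,\lambda_2)$ are regular;
- (G3) $\lambda_1\notin\Sigma(c_1)+\mathbb K+c_1\mathbb K$.

**Lemma 4.** *The set $\mathcal Z_N$ is null.*

*Proof.* The eigenvalue pairs $(c,\lambda)$ are those for which (2.6) has a non-zero bounded solution. They form an $F_\sigma$ set with countable sections. By the Lusin–Novikov theorem, $\Sigma(c_1)$ is enumerated by Borel functions $\Sigma_n(c_1)$, and similarly for $\mathbb K$. So $\mathcal Z_N$ is Borel and Fubini's theorem applies.

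With the other speeds fixed, (G1) excludes countably many $c_1$. Regularity of $(c_2,\lambda_2)$ does the same, by Lemma 3, because $\lambda_2$ increases strictly with $c_1$. For fixed $c_1$, the value of $\lambda_1$ determines $\nu$ and then $c_2$. So regularity of $(c_1,\lambda_1)$ excludes countably many $c_2$.

For (G3), call $c_2$ *bad* if, for some $n$ and some $d_0,d_1\in\mathbb C$, the set
$$\{c_1:\ \lambda_1(c_1,c_2)=\Sigma_n(c_1)+d_0+d_1c_1\}$$
has positive measure. If uncountably many values were bad, two such sets with the same $n$ and with $c_2\ne c_2'$ would overlap in positive measure. The analytic function $\lambda_1(\cdot,c_2)-\lambda_1(\cdot,c_2')$ would then be affine.

However, as $c_1\to\infty$ we have $f(\nu)=c_1-2c_2+O(c_1^{-1})$, and hence
$$\lambda_1=2(c_1-c_2)-c_1^{-1}-c_2c_1^{-2}+O(c_1^{-3}).$$
The difference is therefore not affine, and only countably many $c_2$ are bad. For any other $c_2$ and any $c_3,\dots,c_N$, condition (G3) fails on a null set of $c_1$. ∎

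#### 3.2.2. Collisions of solitons moving in arbitrary directions

**Proposition 2.** *Under (G1)–(G3), every formal solution contains in $S_0$ a term $k\,e^{\nu m+f(\nu)t}$ with a constant $k\neq0$. The exponent $(-\nu,-f(\nu))$ is not admissible in $S_N$.*

*Proof.* Since $c_1^2\lambda_2^2=(c_1^2-1)(c_1-c_2)^2$, condition (G1) gives $\lambda_2\notin\mathbb K$. Since $\lambda_2=f(\nu)+c_2\nu$, also $\nu\notin\mathbb K$.

For $j\ge2$, call $\lambda\in\Lambda_j$ *high* if
$$\mathrm{Re}\,\lambda\ge\kappa_1(c_1-c_j)=f(\kappa_1)-c_j\kappa_1 .$$
We claim that every such $\lambda$ is high or belongs to $\mathbb K$. This is true of eigenvalues and is preserved by sums. It is also preserved by transfers between rays, by Lemma 1:

- A mode whose rate along a ray $j\ge2$ lies in $\mathbb K$ belongs to $\mathbb K^2$. This includes the tails.
- A mode sent to the right with a high rate has $\mathrm{Re}\,\mu\le-\kappa_1$, so it arrives with a high rate.
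- A mode sent to the left from $j\ge3$ with a high rate arrives strictly above the threshold.
- The right tail of soliton 1 arrives with rate $\lambda_2$. Every other mode sent to the right by ray 1 has $\mathrm{Re}\,\mu<-\kappa_1$ and arrives strictly above the threshold.

It follows that $\lambda_2$ is not a sum of two elements of $\Lambda_2$. Moreover, the tail of soliton 1 is the only mode sent towards ray 2 with this rate.

Hence $e^{\lambda_2t}p_{2\lambda_2}$ solves the unforced linearized equation and decays at $+\infty$. At $-\infty$, the leading term of $p_{2\lambda_2}$ is a non-zero constant times $e^{-\kappa_1y_2}$, by matching with $V_1$. If $p_{2\lambda_2}$ had positive degree in $t$, its top coefficient would be a solution that is $o(e^{-\kappa_1y_2})$ at $-\infty$. By Lemma 1 it would be an eigenfunction, contrary to (G2). So $p_{2\lambda_2}$ is a non-zero multiple of the translated solution defining $\mathcal R(c_2,\lambda_2)$. The expansion in $S_1$ thus contains $e^{\nu m+f(\nu)t}$ with a non-zero constant coefficient.

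Now consider the modes sent by ray 2 towards ray 1. Those in $\mathbb K^2$ arrive with rates in $\mathbb K+c_1\mathbb K$. The others have a high rate and $\mathrm{Re}\,\mu\ge\nu$. They arrive with real part at least $\lambda_1$, with equality only for $(\nu,f(\nu))$.

By (G3), $\lambda_1$ is not a sum of two elements of $\Lambda_1$, and $(\nu,f(\nu))$ is the only mode arriving with this rate. As before, $p_{1\lambda_1}$ is a non-zero multiple of the translated solution defining $\mathcal T(c_1,\lambda_1)$. Since $\mathcal T\ne0$, the first assertion follows.

If $N=2$, the exponent $(-\nu,-f(\nu))$ has the negative rate $-\lambda_2$ along ray 2, so it is not admissible. If $N\ge3$, the claim above shows that admissible exponents in $S_N$ with $\mathrm{Re}\,\mu>-\kappa_1$ lie in $\mathbb K^2$. But $\nu<\kappa_1$ and $\nu\notin\mathbb K$. ∎

*Proof of (b).* Fix $a\in(\nu,1)$. By Propositions 1 and 2, the left tail of $v$ contains $k\,e^{\nu m+f(\nu)t}$ at all times. If the collision were elastic, $v(-m,-t)$ would be an incoming $N$-soliton with the same speeds. Its right tail would contain the exponent $(-\nu,-f(\nu))$. Expansions of the form (3.1) are unique, so this contradicts Proposition 2. ∎

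#### 3.2.3. The wake of co-moving solitons

*Proof of (c).* Suppose both alternatives fail for some $\gamma>1$.

*Step 1: the solution decays exponentially on $m\le0$.* By Proposition 1, $v_t$ decays exponentially in $m$. The integral $\int v_t\,dm$ is constant, and it tends to zero as $t\to-\infty$ by (3.3). Thus $u=-\int_{-\infty}^mv_t$ decays exponentially at both ends, and the total energy is finite and conserved. By (2.2), $P$ is bounded.

Fix $\gamma'\in(1,\gamma)$. Put $\phi=1/(1+e^{\varepsilon(m-\gamma't)})$ and $\psi=-\phi_m>0$, so that $|\psi_{mm}|\le\varepsilon^2\psi$. Multiplying (2.2) by $\psi P$ gives
$$\int\psi\big(h^{-4}-\tfrac12\varepsilon^2\big)P^2\le\int\psi h^{-4}GP .$$
On $m<\gamma t$ we have $h=1+o(1)$ and $G^2\le(1+o(1))(2\mathcal E-u^2)$. The region $m>\gamma t$ contributes $O(e^{-\delta t})$. For small $\varepsilon$ and large $t$, it follows that
$$\int\psi P^2\le\gamma'\int\psi(2\mathcal E-u^2)+Ce^{-\delta t}.$$
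Therefore
$$\frac d{dt}\int\phi\,\mathcal E=\int\psi(\gamma'\mathcal E-Pu)\ge-Ce^{-\delta t}.$$
By assumption, $\int\phi\,\mathcal E\to0$ along a sequence of times. Hence $\int_{m<\gamma't}\mathcal E=O(e^{-\delta t})$.

The Green function in (2.2) now shows that $P$ decays exponentially in $L^2\cap L^\infty(m<0)$. At fixed $m$, the quantity $\mathcal E_0=\mathcal E-u^2/2$ satisfies $\partial_t\mathcal E_0=Pv_t$ and tends to zero. So $\sqrt{\mathcal E_0}\le C\int_t^\infty|P|\,dt'$. Consequently $v$, $v_t$ and $v_{tt}$ all decay exponentially in $L^2\cap L^\infty(m<0)$.

*Step 2: a comparison tail.* Write (2.1) as
$$(1-\partial_m^2)v_{tt}-v_{mm}=\partial_m^2\,\Pi(v,v_t,v_{tt}),$$
where $\Pi=P-v-v_{tt}$ vanishes to second order at rest. Fix $a\in(\nu,1)$. We construct a finite real sum
$$\tilde A=\sum_{0<\mathrm{Re}\,\mu\le a}\tilde Q_\mu(m,t)e^{\mu m}$$
that solves this equation formally through order $a$ and equals the sum in (3.1) at $t=0$. Each $\tilde Q_\mu$ is to be a polynomial in $m$ whose coefficients are *decaying* exponential polynomials in $t$.

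Proceed by induction on $\mathrm{Re}\,\mu$. On polynomials of bounded degree times $e^{\mu m}$, the operator $\mathsf f=f(\partial_m)$ has the single eigenvalue $f(\mu)$, whose real part is positive. At each step, $\partial_t^2-\mathsf f^2$ applied to the unknown equals a known decaying exponential polynomial. There is a particular solution of the same kind. Adding $e^{-t\mathsf f}$ applied to a suitable vector fixes its value at $t=0$.

*Step 3: the true tail equals the comparison tail.* Let $r=\chi(v-\tilde A)$, where $\chi$ is smooth, $\chi=1$ for $m\le-m_0-1$ and $\chi=0$ for $m\ge-m_0$. Let $\mathcal Y=L^2\cap L^2(e^{-2am}dm)$. Then $r(0)\in\mathcal Y$ and
$$r_{tt}-\mathsf f^2r=J:=\mathsf f^2\big(\mathbf b\cdot(r,r_t,r_{tt})\big)+J_0 .$$
The term $J_0$ comes from the cut-off and the residual of $\tilde A$, and $\|J_0\|_{\mathcal Y}=O(e^{-\delta t})$. The vector $\mathbf b$ is the mean gradient of $\Pi$ between $v$ and $\tilde A$, restricted to $m\le-m_0$. By Step 1 and dominated convergence,
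$$\sup_{t\ge0}\|\mathbf b\|_\infty+\int_0^\infty(1+t)\|\mathbf b\|_\infty\,dt\longrightarrow0\qquad(m_0\to\infty).$$

By Lemma 1 and Plancherel's theorem, $\mathsf f$ is bounded on both $L^2$ and $\mathcal Y$, and $\|e^{-t\mathsf f}\|\le1$ on both for $t\ge0$. Since $r^+=r_t+\mathsf fr$ tends to zero in $L^2$,
$$r^+(t)=-\int_t^\infty e^{-(t'-t)\mathsf f}J\,dt',\qquad r(t)=e^{-t\mathsf f}r(0)+\int_0^te^{-(t-t')\mathsf f}r^+\,dt' .$$
Together with $r_t=r^+-\mathsf fr$ and $r_{tt}=\mathsf f^2r+J$, these form a linear fixed-point equation for $(r,r_t,r_{tt})$. For large $m_0$ it is a contraction on bounded continuous functions of $t\ge0$ with values in $(L^2)^3$, and also with values in $\mathcal Y^3$. By uniqueness, $r(t)\in\mathcal Y$ for all $t\ge0$.

Hence the sum in (3.1) equals $\tilde A$ for all $t\ge0$, and all its coefficients decay in time. This contradicts the presence of the term $k\,e^{\nu m+f(\nu)t}$.

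For the last sentence of (c), recall that $h_t=-h^2u_m$. Convergence to a right-moving train would give the assumed bounds, and would make both alternatives fail for any $\gamma>1$ below its slowest speed. ∎

*Proof of (d).* Without rule 1, $\Lambda_2$ is generated by $\lambda_2$ and rates of larger real part. Likewise, $\Lambda_1$ is generated by $\kappa_2(c_1-c_2)$, by $\lambda_1$, and by rates of real part larger than $\lambda_1$. Regularity of $(c_2,\lambda_2)$ includes $\kappa_1+\nu\notin\kappa_2\mathbb N$, so $\lambda_1$ is not a multiple of $\kappa_2(c_1-c_2)$.

For this solution, the proof of Proposition 2 therefore needs only (G2). Both $\lambda_1$ and $\lambda_2$ tend to zero at the diagonal, so Lemma 3 gives (G2) in a neighbourhood of it. ∎

## 4. Discussion

Multi-soliton configurations of any size are the exact past asymptotics of SGN solutions. The resemblance with KdV observed by Fu et al. (2024) nevertheless stops short of elasticity. For almost all speeds, double, triple and higher collisions are inelastic, whether overtaking or frontal. In the co-moving case, no readjustment of the number, speeds or positions of the outgoing right-moving solitons can remove the wake. The two terms of (2.9) cancel to leading order as $c\to1$, which is consistent with the integrability of the KdV limit.

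The results have limits. The set $\mathcal Z_N$ is not explicit, so the theorem does not decide an individually prescribed set of speeds outside the range in (d). In particular, it does not cover reflection at a wall, where $c_2=-c_1$. For frontal collisions, only exponential convergence to the outgoing solitons is excluded. Global existence through the collision, the size of the wake and the attraction of general initial data to soliton trains are not addressed.
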